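# Existence and non-uniqueness of Leray–Hopf solutions for the three-dimensional Oldroyd-B model without stress diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the incompressible Oldroyd-B model on the three-dimensional torus, with the upper-convected derivative and without stress diffusion. We prove that every initial datum of finite free energy has a global weak solution which satisfies the energy equality and the free-energy inequality at all times. The equations hold in their usual form: all products are locally integrable, and no defect measure appears.

We also show that these conditions do not determine the motion. The solution is unique precisely when the initial velocity is constant and the initial stress is constant and isotropic. In particular, weak–strong uniqueness fails. Both results follow from an h-principle, proved by convex integration with thin moving tubes of stress.

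## 1 Introduction

Models for polymeric fluids and soft tissues often describe the elastic response by a symmetric positive definite tensor $B$, which is transported and stretched by the velocity $v$ and relaxes towards the identity. The Oldroyd-B law reads

$$\partial_tB+(v\cdot\nabla)B-\nabla v\,B-B(\nabla v)^\top+B-I=\alpha\Delta B. \tag{1.1}$$

The classical model has $\alpha=0$ and the elastic energy density $\frac12(\operatorname{Tr}B-\ln\det B-3)$. Garcke and Trautwein [12] couple an equation of this type to a phase-field model for tumour growth and construct global weak solutions in two and three dimensions. Their proof uses two changes to the classical model: stress diffusion $\alpha>0$, and an energy that is quadratic in $B$. Without them, the energy controls $B$ only in $L^\infty_tL^1_x$ and $\nabla v$ only in $L^2_{t,x}$. These bounds do not even define the product $\nabla v\,B$.

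For the classical model, local strong solutions go back to Guillopé and Saut [13]. Global weak solutions for large data have been obtained for modified laws. Lions and Masmoudi [15] treat the corotational derivative, and [17, 6] treat nonlinear relaxation such as the Giesekus law. With stress diffusion, there are results in two dimensions [2, 8], and in three dimensions for an energy with a quadratic part [3]. Generalized solutions of related models, which allow a defect in the stress, are constructed in [10, 1]. The existence of large-data global weak solutions of the classical model is recorded as open in [16]; see [21, 20] for recent accounts of this problem and of its Hookean counterpart.

Convex integration has been applied to hypoviscous elastodynamics [7] and to hyperviscous compressible Oldroyd-type models [14]. With this method, obtaining the energy inequality for *every* datum is a separate difficulty. For the Euler equations it was overcome only recently [22].

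In this work, we prove the analogue of Leray's existence theorem for the classical three-dimensional model, and we determine exactly when the solution is unique.

### 1.1 The full mathematical model

Let $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ and $T\in(0,\infty]$. We look for $v$, $B$ and a pressure $p$ on $(0,T)\times\mathbb T^3$ such that

$$\partial_tv+\operatorname{div}(v\otimes v)-\Delta v+\nabla p=\operatorname{div}B,\qquad \operatorname{div}v=0, \tag{1.2a}$$

$$\mathcal G(v,B):=\partial_tB+\sum_k\partial_k(v_kB)-\nabla v\,B-B(\nabla v)^\top+B-I=0. \tag{1.2b}$$

All coefficients are set to one. Other positive values only change constants in the constructions below.

Smooth solutions satisfy the energy equality

$$\int\big(|v(t)|^2+\operatorname{Tr}B(t)\big)+\int_0^t\!\!\int\big(2|\nabla v|^2+\operatorname{Tr}B-3\big)=\int\big(|v_0|^2+\operatorname{Tr}B_0\big). \tag{1.3}$$

The free energy $\mathcal F=\frac12\int(|v|^2+\operatorname{Tr}B-\ln\det B-3)$ obeys

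$$\mathcal F(t)+\int_0^t\!\!\int\Big(|\nabla v|^2+\tfrac12\operatorname{Tr}(B+B^{-1}-2I)\Big)\le\mathcal F(0). \tag{1.4}$$

With $E=\frac12(|v|^2+\operatorname{Tr}B)$, the local form of (1.3) is

$$\partial_tE+\operatorname{div}\big((E+p)v-Bv\big)-\tfrac12\Delta|v|^2+|\nabla v|^2+\tfrac12(\operatorname{Tr}B-3)=0. \tag{1.5}$$

Given (1.3), the inequality (1.4) is equivalent to

$$\mathcal S[B](t):=\int\ln\det B(t)+\int_0^t\!\!\int(3-\operatorname{Tr}B^{-1})\ \ge\ \int\ln\det B_0. \tag{1.6}$$

Note that $\mathcal S[B]$ increases when $B$ increases in the sense of quadratic forms.

### 1.2 Main results and key strategy

We only assume that the initial free energy is finite.

- **(A1)** $v_0\in L^2(\mathbb T^3;\mathbb R^3)$ and $\operatorname{div}v_0=0$.
- **(A2)** $B_0\in L^1(\mathbb T^3;\mathbb R^{3\times3})$ is symmetric and positive definite a.e., and $\ln\det B_0\in L^1(\mathbb T^3)$.

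The data are called *uniform* if $v_0$ is constant and $B_0$ is a constant multiple of $I$. They are called *smooth* if they are $C^\infty$ and $B_0$ is positive definite everywhere. We collect the products in $Q(v,B,p):=(v\otimes B,\ \nabla v\otimes B,\ pv)$.

**Definition 1.1 (Leray–Hopf solution).** A triple $(v,B,p)$ is a Leray–Hopf solution on $[0,T)$ if the following hold.

1. We have $v\in C([0,T);L^2)\cap L^2_{\rm loc}([0,T);H^1)$ and $B\in C([0,T);L^1)$, with $v(0)=v_0$ and $B(0)=B_0$. Each $B(t)$ is symmetric and positive definite a.e.
2. The functions $p$ and $Q(v,B,p)$ belong to $L^1_{\rm loc}((0,T)\times\mathbb T^3)$, and (1.2) holds in distributions.
3. The equality (1.3) and the inequality (1.4) hold for every $t\in[0,T)$.

**Theorem 1.2 (Existence).** *Let (A1)–(A2) hold. Then there is a Leray–Hopf solution on $[0,\infty)$. It satisfies $v\in C((0,\infty);H^1)$ and the local energy equality (1.5). For smooth data, $p$ and $Q(v,B,p)$ are integrable up to $t=0$.*

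**Theorem 1.3 (Uniqueness and non-uniqueness).** *Let (A1)–(A2) hold.*

*(i) For uniform data, the pair $(v,B)$ is unique among Leray–Hopf solutions.*

*(ii) For all other data and every $t_0>0$, there are infinitely many solutions as in Theorem 1.2 whose stresses are pairwise different on $(0,t_0)$.*

*(iii) A smooth solution on $[0,t_0]\times\mathbb T^3$ with positive definite $B$ extends to a solution as in Theorem 1.2.*

For smooth non-uniform data, (ii) gives Leray–Hopf solutions that differ from the classical solution on $(0,t_0)$, however small $t_0$ is. Thus weak–strong uniqueness fails, even under (1.5).

Both theorems rest on a more general statement. A *tolerance* is a function $\delta(t)=e^{-t}\delta_0(t)$, where $\delta_0:(0,T)\to(0,1]$ is smooth and non-decreasing with $\delta_0(0+)=0$.

**Definition 1.4 (Subsolution).** A subsolution is a smooth triple $(\bar v,\bar B,\bar p)$ on $(0,T)\times\mathbb T^3$ that satisfies (1.2a), (1.3) and item 1 of Definition 1.1. It is *$\delta$-strict* if $\bar B-\delta I$ is positive definite and satisfies (1.6).

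The constitutive law (1.2b) does not appear in this definition.

**Theorem 1.5 (h-principle).** *Let $(\bar v,\bar B,\bar p)$ be a $\delta$-strict subsolution. Then there is a Leray–Hopf solution with the same data such that $v\in C((0,T);H^1)$, (1.5) holds, and*

$$\|v(t)-\bar v(t)\|_{H^1}+\|B(t)-\bar B(t)\|_{L^1}\le\delta(t),\qquad B(t)\ge\bar B(t)-\delta(t)I$$

*for all $t\in(0,T)$. If $\mathcal G(\bar v,\bar B)$, $\bar p$ and $Q(\bar v,\bar B,\bar p)$ are integrable up to $t=0$, then so are $p$ and $Q(v,B,p)$.*

**Corollary 1.6 (Stress diffusion).** *Let $\alpha>0$ and $T<\infty$. Let $(\bar v,\bar B,\bar p)$ be a smooth solution of (1.2a), (1.1) on $[0,T]\times\mathbb T^3$, with $\bar B$ positive definite and $B_0$ non-constant. Then $(\bar v,\bar B)$ is a uniform limit in $H^1\times L^1$ of Leray–Hopf solutions of (1.2) with the same data.*

We comment on the scope of these results. They concern the fluid model on $\mathbb T^3$, without a phase field, and the proof does not work in two dimensions. The inequality (1.4) is asserted only from the initial time. We do not claim that $B$ is a renormalized solution, or that it is represented by the deformation gradient of a flow. Existence in such a smaller class is not settled here. Theorem 1.3 shows that some restriction beyond the energy laws is needed for weak–strong uniqueness.

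We now explain the key strategy. A line in three dimensions has zero $H^1$-capacity. Hence a periodic array of tubes, with spacing $1/\lambda$ and relative radius $r$, can be dragged through the fluid at speed $c$ at a viscous cost of order $c^2\lambda^2/|\ln r|$. If the tubes carry the small mean stress $a/c$, they produce a stress flux $a$ of order one. By straining the tubes instead, one produces a source. These two operations can cancel any error in (1.2b) whose trace has zero mean.

The main difficulty is to keep (1.2a) exact while the increments of $\nabla v\otimes B$ remain summable in $L^1$. For this, we lay out the forces acting on a tube as a trail of stress along its direction of motion, and we measure errors in an anisotropic seminorm.

The framework of subsolutions is due to De Lellis and Székelyhidi [11], and tube-shaped building blocks to Daneri and Székelyhidi [9]. Carrying a flux by concentrated, moving densities is an idea from the theory of the scalar continuity equation, due to Modena and Székelyhidi [19] and Modena and Sattig [18]; see [4, 5] for positive densities. We also use two classical devices, the planar Stokeslet and Airy's stress function.

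Section 2 constructs strict subsolutions for all non-uniform data. Section 3 contains the correction step. In Section 4, we iterate it and pass to the limit.

### 1.3 Notation

We write $(\nabla v)_{ij}=\partial_jv_i$, $\mathbb Dv=\frac12(\nabla v+(\nabla v)^\top)$, $a\odot a'=a\otimes a'+a'\otimes a$ and $\partial_n=n\cdot\nabla$. Matrices carry the Frobenius norm. Integrals without a domain are over $\mathbb T^3$, and $\|\cdot\|$ without an index is the norm of $L^1((0,T)\times\mathbb T^3)$. The operator $\mathcal R=2\mathbb D\Delta^{-1}$ satisfies $\operatorname{div}\mathcal Rw=w$ for solenoidal $w$ of zero mean.

We set $b_0=\frac13\int\operatorname{Tr}B_0$ and $b(t)=1+(b_0-1)e^{-t}$. Then $\mathcal S[bI]\equiv3\ln b_0$. With

$$\mathcal W[v](t):=\|v(0)\|_{L^2}^2-e^t\|v(t)\|_{L^2}^2+\int_0^te^s\big(\|v\|_{L^2}^2-2\|\nabla v\|_{L^2}^2\big)\,ds,$$

the energy equality (1.3) is equivalent to

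$$\int\operatorname{Tr}B(t)=3b(t)+e^{-t}\mathcal W[v](t). \tag{1.7}$$

For smooth solutions of (1.2a), the time derivative of the left-hand side of (1.3) equals $\int\operatorname{Tr}\mathcal G(v,B)$.

## 2 Approximation with smooth subsolutions

**Theorem 2.1 (Existence of strict subsolutions).** *Let (A1)–(A2) hold, with non-uniform data. Then there are a tolerance $\delta$ and a $\delta$-strict subsolution on $(0,\infty)$. For smooth data, $\bar v\in C([0,\infty);H^1)$, and $\mathcal G(\bar v,\bar B)$, $\bar p$ and $Q(\bar v,\bar B,\bar p)$ are integrable up to $t=0$.*

We first prescribe a stress that leaves room in (1.6). We then use a small part of this room to regularize the velocity.

### 2.1 A reference stress

A *reference stress* is a symmetric field $\Sigma\in C([0,\infty);L^1)$, smooth for $t>0$, such that

$$\Sigma(0)=B_0,\qquad \int\operatorname{Tr}\Sigma=3b,\qquad \Sigma-bI\in L^2((0,\infty)\times\mathbb T^3).$$

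Let $v\in C_w([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$ be solenoidal with $v(0)=v_0$. We call $v$ a *controlled flow* if

$$\partial_tv+\operatorname{div}(v\otimes v)-\Delta v+\nabla p=\operatorname{div}(\Sigma+R) \tag{2.1}$$

for symmetric matrix-valued measures $R(t)$ with total variation $\|R(t)\|_{TV}\le1$, and if

$$\|v(t)\|_{L^2}^2+\int_0^t\|\nabla v\|_{L^2}^2\le\|v_0\|_{L^2}^2+\int_0^t\|\Sigma-bI\|_{L^2}^2. \tag{2.2}$$

For such a flow we put $\theta_v(t)=\frac23\int_0^te^{s-t}\int\Sigma:\nabla v\,dx\,ds$.

**Lemma 2.2.** *There are a reference stress $\Sigma$, a tolerance $\delta$ and a positive definite field $B_*$ satisfying (1.6), such that*

$$\Sigma+(\theta_v-\delta)I\ge B_*\qquad\text{for every controlled flow }v. \tag{2.3}$$

*For smooth data, $\Sigma(t)$ is bounded in every $C^k(\mathbb T^3)$, and $\partial_t\Sigma$ is integrable up to $t=0$.*

**Proof.** Let $t_1\in(0,1]$ be a small parameter. The constants below do not depend on it.

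*Case 1: $B_0\not\equiv b_0I$.* By strict concavity and the inequality of arithmetic and geometric means,

$$d_0:=3\ln b_0-\int\ln\det B_0>0.$$

Put $\tau=\min\{t,t_1\}$. Choose a smooth non-decreasing $\chi$ on $(0,\infty)$ with $\chi(0+)=0$ and $(\tau/t_1)^{1/8}\le\chi\le1$. With a standard mollifier $\rho_\ell$, define

$$\Sigma=\frac b{b_0}\Big[(1-\chi)\,B_0*\rho_{t^{1/6}}+\chi\,b_0I\Big].$$

Then $\Sigma-bI$ vanishes for $t\ge t_1$, and its $L^2$ norm is at most $Ct^{-1/4}$. By (2.2), $|\theta_v|\le C_0e^{-t}\tau^{1/4}$. Hence (2.3) holds for any tolerance $\delta\le e^{-t}\tau^{1/4}$ and

$$B_*=\Sigma-(C_0+1)e^{-t}\tau^{1/4}I=\frac b{b_0}\Big[(1-\chi)\,B_0*\rho_{t^{1/6}}+\chi(1-\mu)b_0I\Big],$$

where $0\le\mu(t)\le Ct_1^{1/4}e^{-t}$. For small $t_1$ we have $\mu\le\frac12$ and $B_*\ge b\chi(1-\mu)I$. The concavity of $\ln\det$ and the identity $\ln(b/b_0)=\int_0^t(1/b-1)\,ds$ give

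$$\mathcal S[B_*]-\int\ln\det B_0\ge\chi\big(d_0+3\ln(1-\mu)\big)-\int_0^t\frac3b\Big(\frac1{\chi(1-\mu)}-1\Big)ds.$$

The last integral is at most

$$Ct_1(\tau/t_1)^{7/8}+Ct_1^{1/4}\min\{t,1\}\le Ct_1^{1/4}\chi.$$

The right-hand side is therefore at least $\chi(d_0-Ct_1^{1/4})$, which is positive for small $t_1$.

*Case 2: $B_0=b_0I$ and $v_0$ is not constant.* Choose a smooth solenoidal $\phi$ with $-\frac12\int\Delta\phi\cdot v_0=1$. Let $g$ be smooth, with $0\le g(t)\le t$, $g(t)=t$ on $[0,t_1/2]$ and $g=0$ on $[t_1,\infty)$. For $\varepsilon\in(0,1]$, set

$$\Sigma=bI+\varepsilon g\,\mathbb D\phi.$$

By (2.1)–(2.2), the function $\int\mathbb D\phi:\nabla v=-\frac12\int\Delta\phi\cdot v$ is Lipschitz in time, uniformly in $v$, $t_1$ and $\varepsilon$. Fix $t_1$ so that it is at least $\frac12$ on $(0,t_1)$. Then

$$\theta_v\ge2\theta_*,\qquad\theta_*:=\frac\varepsilon6\int_0^te^{s-t}g(s)\,ds.$$

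Thus (2.3) holds with $B_*=\Sigma+\theta_*I$ and any tolerance $\delta\le\theta_*$.

The function $\beta=b+\theta_*$ solves $\beta'=1-\beta+\varepsilon g/6$, so that

$$\mathcal S[\beta I]=3\ln b_0+\int_0^t\frac{\varepsilon g}{2\beta}\,ds.$$

Since $\mathbb D\phi$ is trace-free, Taylor expansion gives, for small $\varepsilon$,

$$\mathcal S[B_*]\ge\mathcal S[\beta I]-C\varepsilon^2\Big(g^2+\int_0^tg^2\,ds\Big).$$

We have $g\le1$ and $g(t)^2\le8\int_0^tg\,ds$. Hence $B_*$ is positive definite and satisfies (1.6) if $\varepsilon$ is small.

In both cases, the assertion for smooth data follows from the formula for $\Sigma$. ∎

### 2.2 A strongly continuous controlled flow

**Lemma 2.3.** *Let $\Sigma$ and $\delta$ be as in Lemma 2.2, and let $\varepsilon\in(0,1]$. There is a controlled flow $v\in C([0,\infty);L^2)$ with*

$$\|R(t)\|_{TV}\le\varepsilon\delta(t),\qquad e^{-t}\mathcal W[v]\ge3\theta_v.$$

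**Proof.** Let $v_k$ solve the Fourier–Galerkin approximation of (2.1), with modes up to $k$ and with the control

$$R_k=\varepsilon\delta(t)\,\frac{|\mathbb Dv_k|^{2k-2}\,\mathbb Dv_k}{\big(1+\|\mathbb Dv_k\|_{L^{2k}}^{2k}\big)^{1-1/(2k)}}.$$

Then

$$\|R_k\|_{L^1}\le\varepsilon\delta,\qquad\int R_k:\nabla v_k\ge\varepsilon\delta\,\big(\|\mathbb Dv_k\|_{L^{2k}}-1\big)_+.$$

Testing with $v_k$ gives (2.2), so $v_k$ exists globally. It also gives $e^{-t}\mathcal W[v_k]\ge3\theta_{v_k}$ and a uniform bound for $\int_0^\infty\delta\,\|\mathbb Dv_k\|_{L^{2k}}\,dt$.

The derivatives $\partial_tv_k$ are bounded in $L^\infty(0,\infty;H^{-3})$. Along a subsequence, and locally in time, $v_k$ converges in $C_wL^2$, strongly in $L^2L^2$ and weakly in $L^2H^1$. Moreover, $R_k$ converges weakly-$*$. By lower semicontinuity, the limit $v$ is a controlled flow with the two stated bounds, and $\int_0^\infty\delta\|\mathbb Dv\|_{L^s}\,dt$ is bounded uniformly in $s<\infty$. Hence $\mathbb Dv\in L^1_{\rm loc}((0,\infty);L^\infty)$.

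For the spatial mollification $v_\ell=v*\rho_\ell$, equation (2.1) yields

$$\Big|\frac d{dt}\frac12\|v_\ell\|_{L^2}^2\Big|\le\|\nabla v\|_{L^2}^2+\big(\|v\|_{L^2}^2+\|\Sigma\|_{L^1}+1\big)\|\mathbb Dv\|_{L^\infty}.$$

The right-hand side is locally integrable on $(0,\infty)$ and independent of $\ell$. So $\|v(t)\|_{L^2}$ is continuous for $t>0$. Continuity at $t=0$ follows from (2.2). Together with weak continuity, this proves the lemma. ∎

### 2.3 Proof of Theorem 2.1

Take $\Sigma,\delta,B_*$ from Lemma 2.2, and $v,R$ from Lemma 2.3 with $\varepsilon=\frac1{13}$. Let $(\zeta_k)$ be a locally finite partition of unity on $(0,\infty)$ with $\zeta_k\in C_c^\infty$. Write $f^{(k)}$ for the space-time mollification of $f$ at a scale $\ell_k$, and set

$$\bar v=\sum_k\zeta_kv^{(k)},\qquad R'=\sum_k\zeta_k(\Sigma+R-v\otimes v)^{(k)}-\Sigma+\bar v\otimes\bar v+\mathcal R\sum_k\zeta_k'v^{(k)}.$$

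The last sum equals $\sum_k\zeta_k'(v^{(k)}-v)$. It has zero mean, because the mean of $v$ is conserved. The fields $\bar v$ and $R'$ are smooth, and $\bar v$ solves (2.1) with $R'$ in place of $R$.

Since $v\in C([0,\infty);L^2)\cap L^2_{\rm loc}H^1$ and $e^t\delta$ is non-decreasing, we can choose the $\ell_k$ so small that $\bar v-v\in L^2(0,\infty;H^1)$ and

$$\|\bar v-v\|_{L^2}\le\delta,\qquad\|R'\|_{L^1}\le2\varepsilon\delta,\qquad e^{-t}\big|\mathcal W[\bar v]-\mathcal W[v]\big|\le\frac\delta2$$

for all $t>0$. The field $R''=R'+(|R'|^2+\varepsilon^2\delta^2)^{1/2}I$ is smooth and non-negative, and $\int\operatorname{Tr}R''\le\delta$. Define

$$\bar B=\Sigma+R''+\theta I,\qquad3\theta=e^{-t}\mathcal W[\bar v]-\int\operatorname{Tr}R''.$$

Isotropic terms only change the pressure, so (1.2a) holds. The choice of $\theta$ gives (1.7), and $\bar B(t)\to B_0$ in $L^1$ as $t\to0$. Finally, $\theta\ge\theta_v-\delta/2$, and (2.3) gives $\bar B\ge B_*+\frac\delta2I$. The subsolution is therefore $\frac\delta2$-strict.

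For smooth data, (2.1) with $R=0$ has a local solution on some $[0,t_2]$, which is bounded in every $C^k(\mathbb T^3)$ and smooth for $t>0$. We use this solution on $[0,t_2]$ and start the construction of Lemma 2.3 at $t_2$. We also omit the mollification whenever $\operatorname{supp}\zeta_k\subset(0,t_2)$. Near $t=0$, this gives $\bar v=v$ and $\bar B=\Sigma+\frac13e^{-t}\mathcal W[v]I$, with $\mathcal W[v]$ Lipschitz. The remaining assertions follow from Lemma 2.2. ∎

## 3 Correction of the constitutive law

### 3.1 Setting

A *state* is a smooth solution $U=(v,B,p)$ of (1.2a) on $(0,T)\times\mathbb T^3$ with symmetric $B$. We write $\mathcal G(U)=\mathcal G(v,B)$. Let $J\Subset(0,T)$ be an open interval.

A *perturbation of $U$ in $J$* is a triple $(w,K,q)\in C_c^\infty(J\times\mathbb T^3)$ such that $\tilde U=U+(w,K,q)$ is a state. That is, $K$ is symmetric, $\operatorname{div}w=0$ and

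$$\partial_tw+\operatorname{div}(v\odot w+w\otimes w)-\Delta w+\nabla q=\operatorname{div}K. \tag{3.1}$$

The perturbation is *$\varepsilon$-small* if

$$\sup_t\big(\|w\|_{H^1}+\|K\|_{L^1}+\|q\|_{L^1}\big)\le\varepsilon\qquad\text{and}\qquad K\ge-\varepsilon I.$$

In that case, with a constant $C_U$ depending on $U$ and $J$,

$$\mathcal G(\tilde U)-\mathcal G(U)=\mathcal G_1+\mathcal G_2+\mathcal G_3,\qquad\|\mathcal G_1\|\le C_U\varepsilon, \tag{3.2}$$

where

$$\mathcal G_2=-\nabla w\,K-K(\nabla w)^\top,\qquad\mathcal G_3=\partial_tK+((v+w)\cdot\nabla)K.$$

Moreover,

$$\|Q(\tilde U)-Q(U)\|\le C_U\varepsilon+\big\||w|(|K|+|q|)\big\|+\big\||\nabla w||K|\big\|. \tag{3.3}$$

Let $\mathcal M$ consist of $I$ and of all matrices $n\otimes n$ with $n\in\mathbb Q^3$ and $|n|=1$. For scalar or vector fields we put

$$\|j\|_I=\|j\|,\qquad\|j\|_{n\otimes n}=\|j\|+\|\partial_nj\|.$$

A *representation* of a symmetric field $G$ is a finite sum

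$$G=S+\sum_{M\in\mathcal M}(\operatorname{div}j_M)\,M+h(t)I \tag{3.4}$$

with smooth $S$, $j_M$ and $h$. Its *size* is $\|S\|+\sum_M\|j_M\|_M$. We denote the infimum of the sizes by $[\![G]\!]$. This is a seminorm, and $[\![G]\!]\le\|G\|$.

In this section, $C$ denotes an absolute constant. Our goal is the following result.

**Proposition 3.1 (Correction step).** *Let $U$ be a state and $\varepsilon>0$. Suppose that $G$ has a representation of size $N$ which is compactly supported in $J\times\mathbb T^3$. Then there is an $\varepsilon$-small perturbation in $J$ with*

$$[\![\mathcal G(\tilde U)-\mathcal G(U)+G]\!]\le\varepsilon,\qquad\|Q(\tilde U)-Q(U)\|\le CN+\varepsilon.$$

### 3.2 Technical preliminaries

#### 3.2.1 Lattice sums

A *rational frame* is an orthonormal basis $(n_1,n_2,n)$ with rational entries. Every rational unit vector $n$ belongs to such a frame, as one sees by reflecting the standard basis. Let $c\ge0$, and let $\lambda\in\mathbb N$ be such that $\lambda n_1,\lambda n_2,\lambda n\in\mathbb Z^3$. Set

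$$y=\lambda(n_1\cdot x-ct,\ n_2\cdot x),\qquad D=\partial_t+c\,\partial_{n_1}.$$

For $k\in\mathbb Z^2$, let

$$x^k=x-\lambda^{-1}\big((y_1-k_1)n_1+(y_2-k_2)n_2\big).$$

This is the projection of $x$ onto the moving line $\{y=k\}$. For an amplitude $g(t,x)$ and a compactly supported profile $H$ on $\mathbb R^2$, define the periodic function

$$\langle g,H\rangle(t,x)=\sum_{k\in\mathbb Z^2}g(t,x^k)\,H(y-k).$$

Then, for $i=1,2$,

$$\partial_{n_i}\langle g,H\rangle=\lambda\langle g,\partial_iH\rangle,\qquad\partial_n\langle g,H\rangle=\langle\partial_ng,H\rangle,\qquad D\langle g,H\rangle=\langle Dg,H\rangle. \tag{3.5}$$

We also have

$$\|\langle g,H\rangle(t)\|_{L^1}\le\|H\|_{L^1}\big(\|g(t)\|_{L^1}+2\lambda^{-1}\|\nabla g(t)\|_{L^\infty}\big). \tag{3.6}$$

Indeed, a translation of $x$ orthogonal to $n$ shifts $y$ and fixes every $x^k$. Hence $H\mapsto\int\langle|g|,H\rangle$ is a translation invariant measure on $\mathbb R^2$, and thus a multiple of the Lebesgue measure. Testing it with the unit square gives (3.6). We write $|g|_\lambda$ for the time integral of the bracket in (3.6).

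#### 3.2.2 Profiles

Fix an even function $0\le\varphi\in C_c^\infty((-1,1))$ with $\sum_{k\in\mathbb Z}\varphi(\cdot-k)=1$. For $0<r<\frac1{32}$, put $\varphi_r=r^{-1}\varphi(\cdot/r)$. The function $\varphi_r-\varphi$ is even and has zero integral. It therefore equals $\eta''$ for some $\eta\in C_c^\infty((-1,1))$ with $|\eta|,|\eta'|\le1$. Define

$$W=\varphi_r(y_1)\varphi_r(y_2),\quad W_0=\varphi(y_1)\varphi(y_2),\quad Y_1=\eta(y_1)\varphi_r(y_2),\quad Y_2=\varphi(y_1)\eta(y_2).$$

Then $W-W_0=\partial_1^2Y_1+\partial_2^2Y_2$, so that

$$\langle g,W-W_0\rangle=\operatorname{div}\Big(\lambda^{-1}\sum_{i=1}^2\langle g,\partial_iY_i\rangle n_i\Big).$$

Moreover, $|\langle g,W_0\rangle-g|\le2\lambda^{-1}\|\nabla g\|_{L^\infty}$. For fixed $g\in C_c^\infty(J\times\mathbb T^3)$ and $M\in\{I,n\otimes n\}$, we obtain, uniformly in $r$,

$$\|\langle g,W_0\rangle-g\|_M+[\![\langle g,W-W_0\rangle M]\!]=O(\lambda^{-1}). \tag{3.7}$$

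A family of smooth functions $H=H_r$ supported in $[-1,1]^2$ is a *trail profile* if, uniformly in $r$,

$$\|\partial_1H\|_{L^1}+\int_{\mathbb R}\sup_{y_1}\big(|H|+|y_2||\partial_2H|\big)\,dy_2\le C.$$

It is *regular* if, in addition, $\|\partial_2H\|_{L^1}\le C$. By scaling, $Y_1$ and $\partial_1Y_1$ are trail profiles, and $Y_2$ and $\partial_2Y_2$ are regular trail profiles.

#### 3.2.3 The flow around a tube

**Lemma 3.2.** *Let $L=\ln\frac1{8r}$. There is a smooth, $\mathbb Z^2$-periodic, solenoidal field $V:\mathbb R^2\to\mathbb R^2$ of zero mean with the following properties.*

*(i) $V=(1,0)$ within distance $2r$ of $\mathbb Z^2$. Moreover, $|V|\le C$ and $\|V\|_{H^1(\mathbb T^2)}^2\le C/L$.*

*(ii) For every trail profile $H$, we have $\int_{\mathbb R^2}(|\nabla V||H|+|V_2||\partial_2H|)\,dy\le C$.*

*(iii) There are a trail profile $Z_1$, a regular trail profile $Z_2=\varphi(y_1)z(y_2)$ and a periodic function $\Pi$ with $\|\Pi\|_{L^1(\mathbb T^2)}\le C/L$, such that*

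$$\Delta V=\frac1L\sum_{k\in\mathbb Z^2}(\partial_1Z_1+\partial_2Z_2)(\cdot-k)\,(1,0)+\nabla\Pi.$$

**Proof.** Let $\vartheta$ be smooth and non-decreasing, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Put

$$\Gamma_0(s)=-\int_0^s\vartheta(\tau)\,\frac{d\tau}\tau,\qquad\Lambda(s)=L+\Gamma_0(s/r)-\Gamma_0(8s).$$

Then $\Lambda=L$ on $[0,2r]$ and $\Lambda=0$ on $[\frac38,\infty)$, and $s|\Lambda'|+s^2|\Lambda''|\le C$. Let $\psi=L^{-1}y_2\Lambda(|y|)$, and let $V$ be the periodic extension of $(\partial_2\psi,-\partial_1\psi)$. On $[-\frac12,\frac12]^2$,

$$|V|\le C,\qquad|\nabla V|\le\frac C{L(|y|+r)},\qquad|V_2|\le\frac{C|y_2|}{L(|y|+r)}.$$

This gives (i). It also gives $\int_{-1}^1|\nabla V|\,dy_1\le C$ and $\int_{-1}^1|V_2|\,dy_1\le C|y_2|$ for every $y_2$, which proves (ii).

For (iii), let $\Gamma(y)=y_2\Gamma_0(|y|)$. The function $y_2\ln|y|$ is biharmonic away from the origin. Hence $\Delta^2\Gamma$ is supported in $\{|y|\le3\}$. It is odd in $y_2$, so $\Delta^2\Gamma=\partial_2f$ for a smooth $f$ supported in the same disc. With $f_s=s^{-2}f(\cdot/s)$ and $F=f_r-f_{1/8}$, scaling gives

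$$L\,\Delta^2\psi=\partial_2F.$$

On $\mathbb T^2$, the field $\Delta V-L^{-1}F\,(1,0)$ is thus curl-free with zero mean. It is the gradient of $\Pi=-L^{-1}\Delta^{-1}\partial_1F$. Since $\nabla\Delta^{-1}$ has an integrable kernel, $\|\Pi\|_{L^1}\le C/L$.

Finally, with $\bar F(y_2)=\int_{\mathbb R}F\,dy_1$, set

$$Z_1=\int_{-\infty}^{y_1}\big(F(s,y_2)-\varphi(s)\bar F(y_2)\big)\,ds,\qquad Z_2=\varphi(y_1)\int_{-\infty}^{y_2}\bar F(s)\,ds.$$

Both functions are supported in $[-1,1]^2$, and $\partial_1Z_1+\partial_2Z_2=F$. The profile bounds follow from $\int_{\mathbb R^2}(|F|+|y_2||\partial_2F|)\,dy\le C$. ∎

#### 3.2.4 Preserving positivity

For a symmetric field $K'\in C_c^\infty(J\times\mathbb T^3)$, the function $P=(|K'|^2+r^2)^{1/2}-r$ is smooth and compactly supported. It satisfies

$$0\le P\le|K'|,\qquad|DP|\le|DK'|,\qquad K'+PI\ge-rI. \tag{3.8}$$

### 3.3 Producing a flux

**Lemma 3.3.** *Let $U$ be a state, $(n_1,n_2,n)$ a rational frame and $M\in\{I,n\otimes n\}$. Let $0\le a\in C_c^\infty(J\times\mathbb T^3)$ and $\varepsilon>0$. Then there are an $\varepsilon$-small perturbation in $J$ and a symmetric $S\in C_c^\infty(J\times\mathbb T^3)$ with*

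$$[\![\mathcal G(\tilde U)-\mathcal G(U)-(\partial_{n_1}a)M-S]\!]\le\varepsilon,\qquad\|S\|+\|Q(\tilde U)-Q(U)\|\le C\|a\|_M+\varepsilon.$$

*If $M=I$, one can take $S=0$.*

**Proof.** We choose first $c$ large, then $\lambda$ large, and then $r$ small. Accordingly, $o(1)$ denotes a quantity whose absolute value satisfies

$$\limsup_{c\to\infty}\ \limsup_{\lambda\to\infty}\ \limsup_{r\to0}\ |o(1)|=0.$$

*Step 1: Construction.* Fix $\chi\in C_c^\infty(J;[0,1])$ equal to one on the time support of $a$. Put $m=a/c$ and

$$w=c\,\chi(t)\big(V_1(y)n_1+V_2(y)n_2\big),\qquad\sigma_0=\langle m,W-W_0\rangle,$$

$$K_1=(v-cn_1)\odot w+w\otimes w+\mathcal R(Dw).$$

Let $K_2$ be the sum of the terms $\langle g,H\rangle A$ in the following table, where $i=1,2$. The last two rows are included only if $M=n\otimes n$.

| $g$ | $H$ | $A$ |
|---|---|---|
| $-c\lambda\chi/L$ | $Z_1$ | $n_1\otimes n_1$ |
| $-c\lambda\chi/L$ | $Z_2$ | $n_1\odot n_2$ |
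| $-\lambda^{-1}\partial_nm$ | $\partial_iY_i$ | $n_i\odot n$ |
| $\lambda^{-2}\partial_n^2m$ | $Y_i$ | $n_i\otimes n_i$ |

Set $K'=K_1+K_2$, take $P$ as in (3.8), and define

$$K=\sigma_0M+K'+PI.$$

*Step 2: The momentum equation.* Since $\operatorname{div}(n_1\odot w)=\partial_{n_1}w$, we have

$$\operatorname{div}K_1=\partial_tw+\operatorname{div}(v\odot w+w\otimes w).$$

The function $\langle\chi,Z_2\rangle$ does not depend on $y_1$. By Lemma 3.2(iii), the first two rows of the table therefore have total divergence $-\Delta w+\nabla(c\lambda\chi\Pi(y))$.

If $M=n\otimes n$, put $\Psi_i=\lambda^{-2}\langle m,Y_i\rangle$. The last two rows, together with $\sigma_0M$, add up to

$$\sum_{i=1}^2\Big(\partial_{n_i}^2\Psi_i\ n\otimes n-\partial_{n_i}\partial_n\Psi_i\ n_i\odot n+\partial_n^2\Psi_i\ n_i\otimes n_i\Big).$$

This is a sum of Airy stresses and has zero divergence. Thus (3.1) holds with $q=c\lambda\chi\Pi+P$ if $M=n\otimes n$, and with $q=c\lambda\chi\Pi+P+\sigma_0$ if $M=I$.

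*Step 3: Estimates for the correctors.* The fields $w$, $Dw$ and $D^2w$ are bounded independently of $r$. By Lemma 3.2(i), they tend to zero in $H^1$ as $r\to0$, uniformly in time. Hence

$$\sup_t\big(\|w\|_{H^1}+\|K_1\|_{H^1}+\|DK_1\|_{L^2}\big)\to0\qquad\text{as }r\to0. \tag{3.9}$$

Now let $\sigma=\langle g,H\rangle$ be a coefficient from the table. For the third row, $c\lambda|g|_\lambda\le\|\partial_na\|+o(1)$. For the other rows, $c\lambda|g|_\lambda=o(1)$. In all cases $\lambda|g|_\lambda=o(1)$. By (3.5)–(3.6),

$$c\sup_t\|\sigma\|_{L^1}+\|D\sigma\|+\|\partial_n\sigma\|+\|\partial_{n_1}\sigma\|=o(1). \tag{3.10}$$

If $H$ is regular, then also $\|\partial_{n_2}\sigma\|=o(1)$. Furthermore,

$$(w-cn_1)\cdot\nabla\sigma=c\lambda\big\langle g,\ (\chi V_1-1)\partial_1H+\chi V_2\partial_2H\big\rangle.$$

Lemma 3.2(ii) and (3.6) therefore give

$$\big\||\nabla w|\,\sigma\big\|+\|(w-cn_1)\cdot\nabla\sigma\|\le Cc\lambda|g|_\lambda. \tag{3.11}$$

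On the support of $\langle m,W\rangle$, we have $w=cn_1$ and $\nabla w=0$. Thus

$$\big\||\nabla w|\sigma_0\big\|\le\|m\|_{L^\infty}\|\nabla w\|=o(1).$$

We also have $\sigma_0\ge-\|a\|_{L^\infty}/c$, $\sup_t\|\sigma_0\|_{L^1}=o(1)$ and $c\|\sigma_0\|\le2\|a\|+o(1)$.

Together with (3.8)–(3.11), this shows that the perturbation is $o(1)$-small. Define

$$S=\mathcal G_2+((w-cn_1)\cdot\nabla)K_2.$$

Using $|w|\le Cc$ in (3.3), we obtain

$$\|S\|+\|Q(\tilde U)-Q(U)\|\le C\|a\|_M+o(1).$$

If $M=I$, the third row is absent. Then $\|S\|=o(1)$, and $S$ can be dropped.

*Step 4: The transport terms.* Write $\mathcal G_3=DK+(u\cdot\nabla)K$ with the solenoidal field $u=v+w-cn_1$, which satisfies $|u|\le C_U+Cc$. We treat the parts of $K$ in turn.

- The contribution of $K_1$ is $o(1)$ in $L^1$, by (3.9).
- The contribution of $PI$ is $(DP+\operatorname{div}(Pu))I$. It has size $o(1)$, by (3.8)–(3.10).
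- For a term $\sigma A$ of $K_2$, we have $\|D\sigma\|=o(1)$, and the part involving $w-cn_1$ is contained in $S$. There remains $\operatorname{div}(\sigma v)A$. If $H$ is regular, this is $o(1)$ in $L^1$. Otherwise $A=n_1\otimes n_1$, or
$$A=n_1\odot n=\tfrac{25}{24}(n_+\otimes n_+-n_-\otimes n_-),\qquad n_\pm=\tfrac15(3n_1\pm4n).$$
The corresponding norms of the flux $\sigma v$ only involve derivatives along $n_1$ and $n$. They are $o(1)$ by (3.10).

It remains to treat $\sigma_0M$. By (3.5) and (3.7), $[\![(D\sigma_0)M]\!]=o(1)$. Since $w=cn_1$ on the support of $\langle m,W\rangle$,

$$\sigma_0u=a\,n_1+\big(\langle a,W_0\rangle-a\big)n_1-\langle m,W_0\rangle w+\sigma_0v.$$

The last three terms are $o(1)$ in $\|\cdot\|_M$. For the first of them this is (3.7). For the second we use (3.9) and $\partial_nw=0$, and for the third we use $\|\sigma_0\|_M=O(1/c)$. The term $an_1$ produces $(\partial_{n_1}a)M$. In view of (3.2), the lemma follows. ∎

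### 3.4 Producing a source

**Lemma 3.4.** *Let $U$ be a state, $n$ a rational unit vector and $\varsigma\in\{\pm1\}$. Let $0\le a\in C_c^\infty(J\times\mathbb T^3)$ and $\varepsilon>0$. Then there is an $\varepsilon$-small perturbation in $J$ with*

$$[\![\mathcal G(\tilde U)-\mathcal G(U)+\varsigma a(3n\otimes n-I)]\!]\le\varepsilon,\qquad\|Q(\tilde U)-Q(U)\|\le C\|a\|+\varepsilon.$$

**Proof.** Complete $n$ to a rational frame, set $c=0$, and take $\chi$ as before. We choose first $\gamma$ large, then $\lambda$ large, and then $r$ small with $1/r\in\mathbb N$. The symbol $o(1)$ refers to this order.

Choose smooth one-periodic functions $\xi$ and $\omega$ with $0\le\xi\le1$, $\int_0^1(1-\xi)\le1/\gamma$, and $\omega'=1$ near $\operatorname{supp}\xi$. Fix $\phi\in C_c^\infty(\mathbb R^2)$ equal to one near $[-1,1]^2$. For $z\in\mathbb R^2$ and $s\in\mathbb R$, let

$$X(z,s)=-\tfrac12\phi(z)\omega'(s)(z_1n_1+z_2n_2)+\omega(s)\big(\phi(z)+\tfrac12z\cdot\nabla\phi(z)\big)n.$$

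With $s=\lambda\,n\cdot x/r$, define

$$w=\varsigma\gamma\chi(t)\,\frac r\lambda\sum_{k\in\mathbb Z^2}X\Big(\frac{y-k}r,\ s\Big),\qquad\sigma_0=\gamma^{-1}\langle a,W\rangle\,\xi(s)\ge0.$$

The map $x\mapsto(y,s)$ preserves the Lebesgue measure of $\mathbb T^3$. A direct computation shows that $w$ is solenoidal and has zero mean. On the support of $\sigma_0$,

$$\nabla w=\mathbb Dw=\tfrac12\varsigma\gamma(3n\otimes n-I). \tag{3.12}$$

For fixed $\gamma$ and $\lambda$, the spatial support of $w$ has measure $O(r^2)$, and $|\nabla^jw|=O(r^{1-j})$. Hence

$$\|w\|_{L^\infty}+\|w\|_{H^1}+\|\nabla^2w\|_{L^1}=O(r)$$

uniformly in time. The same holds for the time derivatives of $w$. Set

$$K'=v\odot w+w\otimes w+\mathcal R(\partial_tw)-2\mathbb Dw,\qquad K=K'+(\sigma_0+P)I,\qquad q=\sigma_0+P,$$

with $P$ as in (3.8). Then (3.1) holds, and

$$\sup_t\big(\|K'\|_{L^2}+\|\nabla K'\|_{L^1}+\|\partial_tK'\|_{L^1}+\|\sigma_0\|_{L^1}+\|\partial_t\sigma_0\|_{L^1}\big)=o(1).$$

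The perturbation is therefore $o(1)$-small. The term

$$\mathcal G_3=\partial_tK+((v+w)\cdot\nabla)K'+\operatorname{div}\big((\sigma_0+P)(v+w)\big)I$$

has size $o(1)$. By (3.12), up to an error which is $o(1)$ in $L^1$,

$$\mathcal G_2=-\varsigma\langle a,W\rangle\,\xi(s)\,(3n\otimes n-I).$$

Now $\|\langle a,W\rangle(1-\xi(s))\|=O(1/\gamma)$, and (3.7) allows us to replace $\langle a,W\rangle$ by $a$. This proves the first estimate. The second follows from (3.3), because (3.6) and (3.12) give $\||\nabla w||K|\|\le C\|a\|+o(1)$. ∎

### 3.5 Proof of Proposition 3.1

Every $a\in C_c^\infty(J\times\mathbb T^3)$ can be written as $a_+-a_-$, where

$$a_\pm=\tfrac12\Big(\chi(t)\sqrt{a^2+\epsilon^2}\pm a\Big)\ge0$$

and $\chi$ is a time cut-off as above. As $\epsilon\to0$, we have $\|a_\pm\|_M\le\|a\|_M+O(\epsilon)$. Since we may replace $n_1$ by $-n_1$ and $\varsigma$ by $-\varsigma$, Lemmas 3.3 and 3.4 apply to amplitudes of any sign.

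We apply the lemmas successively, each time to the state produced by the previous application. The number of applications is determined by the representation (3.4), so the errors can be made to add up to less than $\varepsilon$.

First, for each $M=n\otimes n$ in (3.4), choose a rational frame and write

$$\operatorname{div}j_M=\partial_{n_1}(j_M\cdot n_1)+\partial_{n_2}(j_M\cdot n_2)+\partial_n(j_M\cdot n).$$

The last term has $L^1$ norm at most $\|j_M\|_M$, and we add its contribution to $S$. We cancel the first two terms with Lemma 3.3. Up to an arbitrarily small error, there remains

$$S'+(\operatorname{div}j_I)I+h(t)I,$$

where $S'$ is compactly supported in $J\times\mathbb T^3$ and $\|S'\|\le CN+\varepsilon'$, with $\varepsilon'$ as small as we wish.

Second, let $n^1,\dots,n^6$ be the coordinate vectors $\mathbf e_i$ and the vectors $\frac15(3\mathbf e_i+4\mathbf e_j)$ with $i<j$. The matrices $n^l\otimes n^l$ span the symmetric matrices. Hence

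$$S'=a_0I+\sum_{l=1}^6a_l(3n^l\otimes n^l-I),\qquad\|a_l\|\le C\|S'\|\quad(0\le l\le6).$$

We cancel the six terms of the sum with Lemma 3.4.

Third, write $a_0=\operatorname{div}j_0+\int a_0\,dx$, where $j_0=\nabla\Delta^{-1}(a_0-\int a_0\,dx)$ satisfies $\|j_0\|\le C\|a_0\|$. We cancel $\operatorname{div}(j_0+j_I)I$ with Lemma 3.3 for $M=I$, in the three coordinate directions. This creates no further source.

What remains is a small error and a term $\tilde h(t)I$, which has size zero. The increments of $Q$ add up to at most $CN+\varepsilon$. ∎

## 4 Convergence of the iteration

Sections 4.1 and 4.2 prove Theorem 1.5.

### 4.1 Construction of the sequence

Let $U_0=(\bar v,\bar B,\bar p)$ be a $\delta$-strict subsolution, and put $\bar G=\mathcal G(U_0)$. Choose a locally finite family of open intervals $J_k\Subset(0,T)$, $k\ge1$, and a partition of unity $\zeta_k\in C_c^\infty(J_k)$.

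We construct subsolutions $U_k=(v_k,B_k,p_k)$ with the given data and the following properties.

- **(a)** For all $t$, we have $B_k-B_{k-1}\ge-2^{-k}\delta I$ and
$$\|v_k-v_{k-1}\|_{H^1}+\|B_k-B_{k-1}\|_{L^1}+\|p_k-p_{k-1}\|_{L^1}\le2^{-k}\delta.$$
- **(b)** The error $E_k:=\mathcal G(U_k)-\sum_{l>k}\zeta_l\bar G$ satisfies $[\![E_k]\!]<2^{-k}$.
- **(c)** We have $Q(U_k)-Q(U_{k-1})=Q_k'+Q_k''$, where $Q_k'$ is supported in $J_k\times\mathbb T^3$ and
$$\|Q_k'\|\le C\|\zeta_k\bar G\|+2^{-k},\qquad\|Q_k''\|\le C2^{-k}.$$

Note that $E_0=0$. Given $U_{k-1}$, take a representation of $E_{k-1}$ of size less than $2^{1-k}$. Multiplication by a function of time preserves the form (3.4). We can therefore fix a cut-off $\chi\in C_c^\infty((0,T);[0,1])$ with

$$[\![(1-\chi)E_{k-1}]\!]<2^{-k-1}.$$

Let $\varepsilon>0$. Apply Proposition 3.1 first to $\zeta_k\bar G$ in $J_k$, and then to $\chi E_{k-1}$ in a fixed interval containing $\operatorname{supp}\chi$. The total perturbation $(w,K,q)$ is $2\varepsilon$-small. It is supported in a compact time interval $[t',t'']\subset(0,T)$ that does not depend on $\varepsilon$.

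To restore the energy equality, set

$$v_k=v_{k-1}+w,\qquad p_k=p_{k-1}+q,\qquad B_k=B_{k-1}+K+\theta(t)I,$$

where

$$3\theta=e^{-t}\big(\mathcal W[v_k]-\mathcal W[v_{k-1}]\big)-\int\operatorname{Tr}K.$$

Then (1.2a) and (1.7) hold for $U_k$. The function $\theta$ is smooth and vanishes for $t<t'$. It satisfies $|\theta|\le C_k\varepsilon e^{-t}$ with $C_k$ independent of $\varepsilon\le1$. Since $e^t\delta(t)\ge\delta_0(t')>0$ for $t\ge t'$, property (a) holds for small $\varepsilon$. In particular, $B_k\ge\bar B-\delta I$ is positive definite.

Adding $\theta I$ changes $\mathcal G$ by $(\theta'+\theta)I-2\theta\,\mathbb Dv_k$. It changes $Q$ by at most $C|\theta|(|v_k|+|\nabla v_k|)$ pointwise. By (1.3) and the positivity of $B_k$, the integral $\int_0^Te^{-t}\|v_k\|_{H^1}\,dt$ is bounded in terms of the data. The first change therefore has size $O(\varepsilon)$, and the second has $L^1$ norm $O(\varepsilon)$.

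This gives (b) and (c) for small $\varepsilon$, where $Q_k'$ is the increment from the first application of Proposition 3.1.

### 4.2 Limit passing

By (a), $U_k$ converges to a triple $(v,B,p)$, in the sense that the differences tend to zero in $H^1\times L^1\times L^1$ uniformly in time. The limit satisfies the two estimates in Theorem 1.5. Since $\delta(0+)=0$, it has the required continuity and attains the data. The equations (1.2a) and (1.3) pass to the limit. Moreover, $B\ge\bar B-\delta I$ and the monotonicity of $\mathcal S$ give (1.6), and hence (1.4).

A compact time interval meets only finitely many $J_k$. By (c), $Q(U_k)$ is therefore a Cauchy sequence in $L^1_{\rm loc}((0,T)\times\mathbb T^3)$. Along a subsequence, $v_k$, $\nabla v_k$, $B_k$ and $p_k$ converge a.e., so the limit is $Q(v,B,p)$. If $\bar G$, $\bar p$ and $Q(U_0)$ are integrable up to $t=0$, then (a) and (c) show that $p$ and $Q(v,B,p)$ are as well.

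It follows that $\mathcal G(U_k)\to\mathcal G(v,B)$ in distributions. On a fixed compact time interval and for large $k$, property (b) gives

$$\mathcal G(U_k)=E_k=S+\sum_M(\operatorname{div}j_M)M+h(t)I,\qquad\|S\|+\sum_M\|j_M\|<2^{-k}.$$

Since $U_k$ satisfies (1.3), we have $\int\operatorname{Tr}\mathcal G(U_k)=0$. Thus $3h=-\int\operatorname{Tr}S$ on that interval. Hence $\mathcal G(U_k)\to0$ in distributions, which proves (1.2b).

Finally, every state satisfies

$$\partial_t\tfrac12|v|^2+\operatorname{div}\big((\tfrac12|v|^2+p)v-Bv\big)-\tfrac12\Delta|v|^2+|\nabla v|^2+B:\nabla v=0.$$

This identity passes to the limit, because $v_k$ converges in $H^1$ and $Q(U_k)$ converges in $L^1_{\rm loc}$. Adding half the trace of (1.2b) gives (1.5). This proves Theorem 1.5. ∎

### 4.3 Proof of the main results

**Proof of Theorem 1.2.** For uniform data, take $(v,B,p)=(v_0,b(t)I,0)$. For all other data, combine Theorems 2.1 and 1.5. ∎

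**Proof of Theorem 1.3.** (i) Let $(v,B,p)$ be a Leray–Hopf solution with uniform data. The mean of $v$ equals $v_0$, so Poincaré's inequality gives

$$e^{-t}\mathcal W[v]\le-\|v(t)-v_0\|_{L^2}^2.$$

By (1.7), the function $\beta=\frac13\int\operatorname{Tr}B$ satisfies $\beta\le b-\frac13\|v-v_0\|_{L^2}^2$. Then (1.6) and Jensen's inequality yield

$$3\ln b_0\le\mathcal S[B]\le\mathcal S[\beta I]\le\mathcal S[bI]=3\ln b_0.$$

Equality forces $\beta=b$, and hence $v=v_0$. By strict concavity, it also forces $B=bI$.

(ii) Let $(\bar v,\bar B,\bar p)$ be the $\delta$-strict subsolution from Theorem 2.1. Fix a constant, symmetric, trace-free matrix $A$ with $|A|=1$. Choose $\chi\in C_c^\infty((0,t_0))$ with $0\le\chi\le\delta/2$ and $\chi(t_*)>0$ for some $t_*$. For $k\ge1$, the triple $(\bar v,\bar B+2^{-k}\chi A,\bar p)$ is a $\frac\delta2$-strict subsolution.

Apply Theorem 1.5 to it with a tolerance $\delta_k\le\delta/2$ such that $\delta_k(t_*)\le2^{-k-3}\chi(t_*)$. The resulting stresses $B^k$ satisfy

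$$\tfrac78\,2^{-k}\chi(t_*)\le\|B^k(t_*)-\bar B(t_*)\|_{L^1}\le\tfrac98\,2^{-k}\chi(t_*).$$

They are therefore pairwise different at time $t_*$.

(iii) The smooth solution satisfies (1.3), (1.5) and (1.6), the last with equality. Continue it by the solution of Theorem 1.2 with the smooth data $(v(t_0),B(t_0))$. The glued pair is continuous at $t_0$ in $H^1\times L^1$, and $p$ and $Q$ are integrable on both sides of $t_0$. Thus (1.2) and (1.5) hold across $t_0$. The relations (1.3) and (1.4) follow by addition. ∎

**Proof of Corollary 1.6.** The field $\mathcal G(\bar v,\bar B)=\alpha\Delta\bar B$ has zero mean, so (1.3) holds. Testing (1.1) with $\bar B^{-1}$ gives

$$\mathcal S[\bar B](t)-\int\ln\det B_0=\alpha\int_0^t\!\!\int\sum_{i=1}^3\big|\bar B^{-1/2}(\partial_i\bar B)\bar B^{-1/2}\big|^2.$$

The right-hand side is non-decreasing. It is positive for $t>0$, because $B_0$ is not constant. Since $\bar B$ is uniformly positive definite, every small tolerance satisfies

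$$\mathcal S[\bar B-\delta I](t)\ge\mathcal S[\bar B](t)-C\delta_0(t),$$

with $C$ depending on $\bar B$ and $T$. Hence $(\bar v,\bar B,\bar p)$ is $\delta$-strict for arbitrarily small tolerances, and Theorem 1.5 applies. ∎
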